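# CRITICAL PERCOLATION AND THE TYPICAL CELL OF THE GINIBRE–VORONOI TESSELLATION

Claude

*Autonomous unpublished manuscript*

Color each cell of the Voronoi tessellation of the Ginibre process black with probability $p$, independently. We prove that the critical probability is $1/2$. At $p=1/2$, crossing probabilities stay away from $0$ and $1$ at all scales and are asymptotically independent of the tessellation. The same holds for every independent thinning of the process. No Harris inequality is known for this model, and we replace it by a variance bound that is uniform over all increasing events. We also prove Goldman's conjecture that the area of the typical cell has a smaller variance than in the Poisson case.

**1. Introduction and statement of the main results.** The standard random mosaic of the plane is the Voronoi tessellation of a Poisson process. When the nuclei repel each other, the natural substitute is the Ginibre process $\phi$, the determinantal process on $\mathbb C$ with kernel

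$$K(z,w)=\pi^{-1}\exp\big(z\bar w-|z|^2/2-|w|^2/2\big).$$

Its law is invariant under all isometries. Goldman [14] began the rigorous comparison of the two tessellations. He described the Palm measure of $\phi$ and the law of its typical cell, and he conjectured an inequality for the area of that cell. He also considered the processes $\phi^{\star\alpha}$, $0<\alpha\le1$, obtained up to scaling by keeping each point with probability $\alpha$.

The large-scale geometry of the Poisson–Voronoi tessellation is described by percolation. Bollobás and Riordan [6] proved that the critical probability is $1/2$, and Tassion [24] proved the box-crossing property. Ahlberg, Griffiths, Morris and Tassion [1] showed that crossing probabilities hardly depend on the tessellation. A proof of Cardy's formula has recently been announced [21].

In that model the black and white nuclei are independent Poisson processes, so the averaged law is both symmetric and positively associated. The general crossing theorems [17, 24] need both properties. For the Ginibre process, the black nuclei are negatively associated. Conditioning on $\phi$ restores Harris' inequality but destroys the symmetries. Existing methods without positive association are perturbative [5] or move away from the critical point [19].

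To our knowledge, neither the critical probability nor the box-crossing property was known for the Ginibre–Voronoi tessellation. The closest results are the lower bound $1/2$ for amenable unimodular planar graphs [13], and the existence of a phase transition for discs centered at the points of $\phi$ [11].

Fix $\alpha\in(0,1]$. Give the points $x\in\phi$ independent marks $\sigma_x=1,0,-1$ (black, deleted, white), with probabilities $\alpha p$, $1-\alpha$, $\alpha(1-p)$. Let $\phi^{\pm}$ be the set of points with mark $\pm1$. The black set

$$\mathfrak B=\{z;\ \operatorname{dist}(z,\phi^+)\le\operatorname{dist}(z,\phi^-)\}$$

is, up to scaling, Voronoi percolation on $\phi^{\star\alpha}$. We write $P_p$ for the joint law and $P^\phi_p$ for the conditional (quenched) law given $\phi$. We omit $p$ when $p=1/2$.

Let $B(z,r)$ be the open disc and $B(r)=B(0,r)$. Let $u_p(r)$ be the probability that a black path joins $\overline{B(1)}$ to $\partial B(r)$. Constants $c,C$ are positive and may depend on $\alpha$.

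THEOREM 1. *The critical probability is $1/2$. More precisely:*

(a) *if $p<1/2$, then $u_p(r)\le e^{-c(p)r}$ for large $r$;*

(b) *$u_{1/2}(r)\le r^{-c}$ for large $r$;*

(c) *if $p>1/2$, then almost surely $\mathfrak B$ has exactly one unbounded component.*

Let $\mathrm{Cr}(a,b)$ be the event that a black path crosses $[0,a]\times[0,b]$ from left to right.

THEOREM 2. *For every $\rho\ge1$ there is $c(\rho)>0$ such that, for all $L\ge1$,*

$$c(\rho)\le P\{\mathrm{Cr}(\rho L,L)\}\le P\{\mathrm{Cr}(L,\rho L)\}\le1-c(\rho).$$

THEOREM 3. *For every $\rho\ge1$ and all large $L$,*

$$\operatorname{Var}P^\phi\{\mathrm{Cr}(\rho L,L)\}\le L^{-c}.$$

*Moreover, $\liminf_{L\to\infty}P^\phi\{\mathrm{Cr}(\rho L,L)\}>0$ for almost every $\phi$.*

An event is *increasing* if it is determined by $\mathfrak B$ and persists when $\mathfrak B$ is enlarged. The key result holds for all such events, whatever their scale.

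THEOREM 4. *There is a constant $C$ such that, for every increasing event $A$ with $P(A)>0$,*

$$\operatorname{Var}\sqrt{1+\log(1/P^\phi(A))}\le C. \tag{1}$$

*Consequently, for every $k$ and $a>0$ there is $a'>0$ such that increasing events $A_1,\dots,A_k$ of probability at least $a$ satisfy*

$$P(A_1\cap\dots\cap A_k)\ge a'. \tag{2}$$

The last result answers Problem 4 of [14]. Let $V$ be the area of the typical Ginibre–Voronoi cell, and $V_{\rm P}$ that of the typical Poisson–Voronoi cell of the same intensity. Both have mean $\pi$. The classical numerical evaluation of Gilbert's integral [10, 15] gives $EV_{\rm P}^2=1.280\ldots\pi^2$.

THEOREM 5. *We have $EV^2\le\frac{65}{54}\pi^2<1.21\pi^2$. In particular, $EV^2<EV_{\rm P}^2$.*

Inequality (1) is proved by deleting one point at a time. That a deletion matters no more than a change of color was observed in [1], where it is combined with the box-crossing property. Here that property is the goal, so we argue differently. An entropy bound controls all deletions except those of a few very influential points with many neighbors. These are controlled by resampling $\phi$ in a disc, because irregular configurations remain very rare under conditioning.

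Section 2 collects the background, and Section 3 proves the conditional regularity. Theorem 4 is proved in Section 4. In Section 5 we run Tassion's argument with (2) in place of Harris' inequality. Theorems 1 and 3 are proved in Section 6, and Theorem 5 in Section 7.

**2. Preliminaries.** Let $N_D$ be the number of points in $D$, and let $\mathcal G(z,R)$ be the $\sigma$-algebra generated by $\phi\setminus B(z,R)$. We use four known facts.

(F1) [7, 12] The number $n=N_{B(R)}$ is almost surely determined by $\mathcal G(0,R)$. Given $\mathcal G(0,R)$, the points in $B(R)$ have density proportional to

$$\prod_{i<j}|z_i-z_j|^2\prod_i e^{h(z_i)-|z_i|^2}.$$

Here $h$ is the limit as $r\to\infty$ of the sum of $\log|1-z/x|^2$ over the points $x\in\phi$ with $R\le|x|\le r$. It is bounded and harmonic in $B(R)$. Thus the conditioned process is determinantal. Its kernel $K_R$ is the orthogonal projection of $L^2(B(R))$ onto

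$$\mathcal H=\{q(z)e^{(h(z)-|z|^2)/2};\ q\text{ a polynomial of degree}<n\}.$$

(F2) [8] The $\sigma$-algebra $\bigcap_R\mathcal G(0,R)$ is trivial.

(F3) [18] A determinantal process with Hermitian kernel is negatively associated. That is, square-integrable increasing functions of its restrictions to two disjoint sets have nonpositive covariance.

(F4) [16] For such a process and bounded $D$, the variable $N_D$ is a sum of independent Bernoulli variables.

The correlation measures of $\phi$ are absolutely continuous, so the tessellation is almost surely in general position. Hence a given rectangle has either a black horizontal crossing or a white vertical crossing, and not both. In particular, $P\{\mathrm{Cr}(L,L)\}=1/2$.

The set $\mathfrak B$ is an increasing function of the marks. So is its truncation

$$\mathfrak B_\ell=\{z\in\mathfrak B;\ \operatorname{dist}(z,\phi^+)\le\ell\}.$$

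The trace of $\mathfrak B_\ell$ on a set $D$ is determined by the marked points within distance $\ell$ of $D$. By (F4), a disc of radius $\ell/2$ contains no undeleted point with probability at most $e^{-\alpha\ell^2/4}$. Therefore

$$P_p\{\mathfrak B_\ell\cap B(R)\ne\mathfrak B\cap B(R)\}\le C(1+R/\ell)^2e^{-\alpha\ell^2/4}. \tag{3}$$

The next lemma is a known consequence of negative association [22].

LEMMA 1. *Let $D,D'$ be bounded sets at distance $d>0$. Let $G,G'$ be $[0,1]$-valued functions of $\phi\cap D$ and $\phi\cap D'$. Then $|\operatorname{Cov}(G,G')|\le\operatorname{area}(D)\,e^{-d^2}$.*

PROOF. The functions $N_D\pm G$ and $N_{D'}\pm G'$ are increasing. Apply (F3) for one choice of the two signs and for the opposite choice, and add. This gives

$$|\operatorname{Cov}(G,G')|\le-\operatorname{Cov}(N_D,N_{D'})=\int_D\int_{D'}|K|^2\le \operatorname{area}(D)\,e^{-d^2}.\qquad\square$$

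Conditioning on $\phi$ extends the lemma to events determined by the marked points in $D$ and in $D'$.

The following Poincaré inequality is the continuous form of the spectral gap of the exchange walk for determinantal measures [3].

PROPOSITION 2. *For every bounded measurable function $g$ of configurations,*

$$\operatorname{Var}g(\phi)\le E\sum_{x\in\phi}\big(g(\phi)-g(\phi\setminus\{x\})\big)^2.$$

PROOF. Condition on $\mathcal G(0,R)$. The points $z_1,\dots,z_n$ of $B(R)$ have density $|\psi|^2$, where $\psi$ spans the antisymmetric part of $\mathcal H^{\otimes n}$.

Let $\Pi_i$ be the projection onto $\mathcal H$ in the variable $z_i$. These projections commute. Since $g\psi$ is antisymmetric, $\Pi_1\cdots\Pi_n(g\psi)=\langle g\psi,\psi\rangle\psi$. Hence the conditional variance of $g$ is

$$\|(1-\Pi_1\cdots\Pi_n)g\psi\|^2\le\sum_i\|(1-\Pi_i)g\psi\|^2.$$

The function $g_i=g(\phi\setminus\{z_i\})$ does not depend on $z_i$, so $(1-\Pi_i)g_i\psi=0$. The right-hand side is therefore at most $\sum_i\|(g-g_i)\psi\|^2$.

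Take expectations and let $R\to\infty$. By (F2) and reverse martingale convergence, $E\operatorname{Var}(g\mid\mathcal G(0,R))\to\operatorname{Var}g$. □

**3. Regularity of the conditioned process.** A configuration is *$R$-regular at $z$* if:

- $B(z,3R)$ contains at most $10R^2$ of its points;
- every point of the circle $\partial B(z,2R)$ is within distance $R/2$ of one of its points.

By (F1), this event belongs to $\mathcal G(z,R)$ up to a null set.

PROPOSITION 3. *There is $R_0\ge4$ with the following property, where $R_j=16^jR_0$. For each $z$ there is a finite random index $J(z)\ge0$ such that $\phi$ is $R_{J(z)}$-regular at $z$ and*

$$P\{J(z)=j\mid\mathcal G(z,R_j)\}\le\exp(-cR_j^2\log R_j),\qquad j\ge1. \tag{4}$$

The factor $\log R_j$ is essential, because (4) will have to compensate a loss $e^{CR_j^2}$. Passing from one scale to the next by conditioning is the scheme of the local laws for Coulomb gases [4].

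We work under the conditional law of (F1), with $R\ge4$, and put $\varrho(z)=\pi K_R(z,z)$. All estimates are uniform in $n$ and $h$.

LEMMA 4. (i) *We have $\varrho(z)\le(1-e^{-(R-|z|)^2})^{-1}$.*

(ii) *For each $\varepsilon>0$, all large $R$ and every disc $D\subset B(R/2)$, the count $N_D$ differs from its mean by $\varepsilon R^2$ or more with probability at most $\exp(-c(\varepsilon)R^2\log R)$.*

(iii) *If $n\ge1$, there is a function $U$ such that $\Delta U=4(1-\varrho)$ and $|\nabla(U+\log\varrho)|\le10$ in $B(R/2)$.*

PROOF. (i) For $f\in\mathcal H$, the function $w\mapsto|f(w)|^2e^{|w-z|^2}$ is subharmonic. Integrate the mean value inequality against $e^{-|w-z|^2}$ over $B(z,R-|z|)$. This gives $\pi(1-e^{-(R-|z|)^2})|f(z)|^2\le\|f\|^2$.

(ii) Let $M$ be multiplication by $z$. The operator $(1-K_R)MK_R$ has rank at most one and norm at most $R$. Since $M$ is normal, $K_RM(1-K_R)$ has the same Hilbert–Schmidt norm. Thus

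$$\iint|z-w|^2|K_R(z,w)|^2\,dz\,dw=\|MK_R-K_RM\|_{\rm HS}^2\le2R^2.$$

In $\operatorname{Var}N_D=\int_D\int_{D^c}|K_R|^2$, separate the points $z\in D$ within distance $s$ of $\partial D$ from the others. With (i), we get $\operatorname{Var}N_D\le\pi Rs+2R^2/s^2$. For $s=R^{1/3}$ this is at most $6R^{4/3}$. By (F4) and Bennett's inequality, the probability in (ii) is at most $2(6eR^{-2/3}/\varepsilon)^{\varepsilon R^2}$.

(iii) This is a form of Ward's identity (see [2]). The density $K_R(z,z)$ is obtained by integrating the joint density over the other $n-1$ points. Differentiating that integral gives

$$\nabla\log\varrho(z)=\nabla(h-|z|^2)+2\int\frac{z-w}{|z-w|^2}\big(K_R(w,w)-b_z(w)\big)\,dw,$$

where $b_z(w)=|K_R(z,w)|^2/K_R(z,z)$. Indeed, $K_R(w,w)-b_z(w)$ is the intensity of the reduced Palm process at $z$. Put

$$U(z)=|z|^2-h(z)-2\int\log|z-w|\,K_R(w,w)\,dw.$$

Then $\Delta U=4(1-\varrho)$, and $|\nabla(U+\log\varrho)|\le2\int b_z(w)|z-w|^{-1}dw$. Now $b_z$ is a probability density. By (i), $b_z(w)\le K_R(w,w)\le2/\pi$ on $B(z,1)$. So the last bound is at most $10$. □

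LEMMA 5. *There is $\varepsilon_0>0$ such that, for every $\varepsilon>0$ and all large $R$,*

$$\int_{B(R/2)}(1-\varrho)\le\varepsilon_0R^2\quad\Longrightarrow\quad\int_{B(R/4)}|1-\varrho|\le\varepsilon R^2.$$

PROOF. Take any sequence of conditioned processes with $R\to\infty$ that satisfy the hypothesis. It suffices to find a subsequence along which the second integral is $o(R^2)$.

On $B(1/2)$ put $d_R(z)=1-\varrho(Rz)$. Then $-o(1)\le d_R\le1$ uniformly, and $\int d_R\le\varepsilon_0$. We take $\varepsilon_0<\pi/128$, so that $n\ge1$ and $d_R(z_R)\le1/2$ at some point $z_R\in B(1/8)$.

Rescaling the function $U$ of Lemma 4 and adding a constant, we obtain $U_R$ with

$$\Delta U_R=4d_R,\qquad|U_R(z)+R^{-2}\log\varrho(Rz)|\le5/R.$$

Thus $U_R\ge-o(1)$ and $U_R(z_R)\le o(1)$.

The logarithmic potential of $4d_R$ is bounded and Lipschitz, with absolute constants. Harnack's inequality applies to the harmonic remainder. Hence, along a subsequence, $U_R\to W$ locally uniformly and $d_R\to d$ weakly. The limits satisfy $\Delta W=4d$, $0\le d\le1$ and $\int d\le\varepsilon_0$. Also $W\ge0$, and $W\le C_0$ on $B(7/16)$ for an absolute constant $C_0$.

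On the open set $O=\{W>0\}$ we have $\varrho(Rz)\to0$, so $d=1$ there. Hence $O$ has area at most $\varepsilon_0$. Since $W$ is subharmonic, the mean value inequality on discs of radius $1/16$ gives $W\le256C_0\varepsilon_0/\pi$ on $B(3/8)$. Choose $\varepsilon_0$ so that this is less than $1/64$.

We finish with the usual nondegeneracy argument for the obstacle problem. Suppose that $z_0\in O\cap B(1/4)$. The function $W(z)-|z-z_0|^2$ is harmonic in $O\cap B(z_0,1/8)$. It is positive at $z_0$ and nonpositive on the boundary, which is impossible.

So $W=0$ and $d=0$ in $B(1/4)$. As $d_R\ge-o(1)$, it follows that $\int_{B(1/4)}|d_R|\to0$. □

PROOF OF PROPOSITION 3. We may take $z=0$. Let $\mathcal E(R)$ be the event that the following three conditions hold:

- $N_{B(R/2)}\ge(1/4-\varepsilon_0/(2\pi))R^2$;
- $N_{B(3R)}\le10R^2$;
- each of $64$ discs of radius $R/4$, with equally spaced centers on $\partial B(2R)$, contains a point.

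This event implies $R$-regularity at $0$. We claim that, for large $R$,

$$P\{\mathcal E(R)\setminus\mathcal E(R/16)\mid\mathcal G(0,R)\}\le\exp(-cR^2\log R). \tag{5}$$

If the hypothesis of Lemma 5 fails, the conditional mean of $N_{B(R/2)}$ is less than $(1/4-\varepsilon_0/\pi)R^2$. Then Lemma 4(ii) bounds the probability of $\mathcal E(R)$.

If the hypothesis holds, consider the $66$ discs that define $\mathcal E(R/16)$. They lie in $B(R/4)$. By Lemma 5, each mean count is within $\varepsilon R^2$ of the area divided by $\pi$. For a small fixed $\varepsilon$, failure of $\mathcal E(R/16)$ forces one count to deviate from its mean by $\varepsilon R^2$. Lemma 4(ii) applies again, and (5) follows.

Without conditioning, (F4) and Chebyshev's inequality give $P\{\mathcal E(R)^c\}\le C/R^2$. So almost surely $\mathcal E(R_j)$ holds for all large $j$. Let $J(0)$ be the least $j$ such that $\mathcal E(R_i)$ holds for all $i\ge j$. Then (4) follows from (5). □

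**4. Quenched probabilities, proof of Theorem 4.** Fix an increasing event $A$. For a configuration $\eta$, put

$$F(\eta)=P^\eta(A),\qquad S=\log(1/F),\qquad g=\sqrt{1+S}.$$

Let $F_x^+$, $F_x^0$, $F_x^-$ be the probability of $A$ when the mark of $x$ is set to $1$, $0$, $-1$. Then $F_x^0=F(\eta\setminus\{x\})$. By monotonicity, both $F_x^0$ and $F$ lie between $F_x^-$ and $F_x^+$. Thus

$$|F(\eta\setminus\{x\})-F(\eta)|\le F_x^+-F_x^-. \tag{44a}$$

When $F>0$, put $m_x=(F_x^+-F_x^-)/F$. The level-one inequality for product measures reads

$$\sum_x m_x^2\le8S/\alpha^2. \tag{6}$$

We recall its entropic proof. Let $\nu_x$ be the law of $\sigma_x$ given $A$. The law of all the marks given $A$ has relative entropy $S$ with respect to the product law. So the relative entropies of the $\nu_x$ add up to at most $S$. By Pinsker's inequality, the one at $x$ is at least $\frac12(\nu_x(1)-\nu_x(-1))^2=\alpha^2m_x^2/8$.

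Suppose now that $\eta$ is $R$-regular at $z$, with $R\ge4$. Let $F^\pm$ be the probability of $A$ when all the marks in $B(z,3R)$ are set to $\pm1$.

LEMMA 6. (i) *The numbers $F^\pm$ depend only on $\eta\setminus B(z,R)$.*

(ii) *Both $F(\eta)$ and $F(\eta\setminus\{x\})$, for $x\in B(z,R)$, lie between $e^{-CR^2}F^+$ and $F^+$.*

(iii) *If $F^+>0$ and $F^+\ge\frac32F^-$, then $\sum_{y\in\eta\cap B(z,3R)}m_y^2\ge e^{-CR^2}$.*

PROOF. (i) Let $w$ be at distance $d$ from the circle $\partial B(z,2R)$. By regularity, some point of $\eta$ in $B(z,3R)\setminus B(z,R)$ is within distance $d+R/2$ of $w$.

If $w$ is inside the circle, all points outside $B(z,3R)$ are at distance at least $d+R$. So $w$ has the imposed color. Otherwise, all points of $B(z,R)$ are at distance at least $d+R$, and they do not affect the color of $w$.

(ii) The upper bound follows from (i) and monotonicity. For the lower bound, all marks in $B(z,3R)$ equal $1$ with probability at least $(\alpha/2)^{10R^2}$.

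(iii) Change the marks in $B(z,3R)$ from $-1$ to $1$, one at a time. The increase in probability at $y$ is the probability that $y$ is pivotal, given prescribed values $\pm1$ of the other marks in the disc. It is therefore at most $(2/\alpha)^{10R^2}(F_y^+-F_y^-)$. Hence

$$F/3\le F^+-F^-\le(2/\alpha)^{10R^2}F\sum_{y\in\eta\cap B(z,3R)}m_y.$$

The sum has at most $10R^2$ terms, and the Cauchy–Schwarz inequality concludes. □

PROOF OF THEOREM 4. We first bound the energy

$$\mathcal D=E\,1_{\{F>0\}}\sum_{x\in\phi}\big(g(\phi\setminus\{x\})-g(\phi)\big)^2.$$

Each term is at most $(S(\phi\setminus\{x\})-S(\phi))^2/(1+S(\phi))$.

If $m_x\le1/2$, then (44a) gives $|S(\phi\setminus\{x\})-S(\phi)|\le2m_x$. By (6), these points contribute at most $32/\alpha^2$ to $\mathcal D$.

Call $x$ *essential* if $m_x>1/2$. Fix $z\in\mathbb Z^2$ and $j\ge0$, and write $R=R_j$. Let $\mathcal D(z,j)$ be the contribution of the essential points of $B(z,1)$ on the event $\{J(z)=j\}$.

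If there is such a point $x$, then $F^+\ge F_x^+\ge\frac32F_x^-\ge\frac32F^-$. So the event

$$\Lambda=\{\phi\text{ is }R\text{-regular at }z,\ F^+>0,\ F^+\ge\tfrac32F^-\}$$

occurs. By Lemma 6(i), $\Lambda$ belongs to $\mathcal G(z,R)$, and so does $S^+=\log(1/F^+)$ on $\Lambda$. By Lemma 6(ii), on $\Lambda$ both $S(\phi)$ and $S(\phi\setminus\{x\})$ lie in $[S^+,S^++CR^2]$.

Let $\epsilon_j$ be the right-hand side of (4), with $\epsilon_0=1$. There are at most $10R^2$ points in $B(z,1)$. Conditioning on $\mathcal G(z,R)$, we obtain

$$\mathcal D(z,j)\le CR^6\,E\,\frac{1_\Lambda1_{\{J(z)=j\}}}{1+S^+}\le CR^6\epsilon_j\,E\,\frac{1_\Lambda}{1+S^+}.$$

The condition $J(z)=j$ has now disappeared. On all of $\Lambda$, Lemma 6(ii) and (iii) give

$$\frac1{1+S^+}\le\frac{e^{CR^2}}{1+S}\sum_{y\in\phi\cap B(z,3R)}m_y^2.$$

Sum over $z\in\mathbb Z^2$. Each $y$ is counted at most $CR^2$ times, so (6) yields

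$$\sum_z\mathcal D(z,j)\le e^{CR_j^2}\epsilon_j.$$

This is summable in $j$ by (4). The discs $B(z,1)$ cover the plane, so $\mathcal D\le C$, with $C$ independent of $A$.

If $F(\phi)=0$, then $F_x^+=0$, and so $F(\phi\setminus\{x\})=0$ for every $x$. Proposition 2 therefore gives $\operatorname{Var}\min(g,M)\le C$ for every $M$. Since $P(A)>0$, the variable $g$ is finite with positive probability. Letting $M\to\infty$, we find that it is finite almost surely and that (1) holds.

Suppose that $P(A)\ge a$. Then $P\{F\ge a/2\}\ge a/2$. By (1) and Chebyshev's inequality,

$$Eg\le\sqrt{1+\log(2/a)}+\sqrt{2C/a}.$$

A second use of Chebyshev's inequality gives, for every $\delta>0$, a number $\kappa(a,\delta)>0$ such that

$$P(A)\ge a\quad\Longrightarrow\quad P\{P^\phi(A)\ge\kappa(a,\delta)\}\ge1-\delta. \tag{7}$$

Take $\delta=1/(2k)$. With probability at least $1/2$, all the $P^\phi(A_i)$ are at least $\kappa$. Harris' inequality for the marks gives (2) with $a'=\kappa^k/2$. □

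**5. Box crossings, proof of Theorem 2.** Let $O(t)$ be the event that a black circuit surrounds the origin in the square annulus $\{t\le|z|_\infty\le2t\}$. Let $\widehat O(t)\subset O(t)$ be the same event for $\mathfrak B_{t/2}$. It is determined by the marked points in $\{t/2\le|z|_\infty\le5t/2\}$. For the scales $8^jt$, these sets are disjoint, so the events $\widehat O(8^jt)$ are independent given $\phi$.

By (7), (3) and Markov's inequality, for all $a,\delta>0$ there are $\kappa>0$ and $t_0$ such that

$$t\ge t_0,\quad P\{O(t)\}\ge a\quad\Longrightarrow\quad P\{P^\phi(\widehat O(t))\ge\kappa\}\ge1-\delta. \tag{8}$$

The geometric constructions below are those of Tassion [24]. We give them in full, to show that (2) and (8) are enough.

Let $Q_s=[-s,0]\times[-s/2,s/2]$. For an interval $I$, let $H_s(I)$ be the event that a black path in $Q_s$ joins the left side to $\{0\}\times I$. By symmetry, $P\{H_s([0,s/2])\}\ge1/4$.

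Let $a_s$ be the largest $a\in[0,s/4]$ such that $P\{H_s([a,s/2])\}\ge1/8$. It exists because $\mathfrak B$ is a locally finite union of closed polygons. If $a_s<s/4$, then $P\{H_s((a_s,s/2])\}\le1/8$, and so

$$P\{H_s([0,a_s])\setminus H_s((a_s,s/2])\}\ge1/8. \tag{9}$$

Let $X_s$ be the event that a connected black subset of $Q_s$ meets each vertical side both at a height at least $a_s$ and at a height at most $-a_s$. It is implied by four reflected copies of $H_s([a_s,s/2])$ and a vertical crossing of $Q_s$. By (2), $P(X_s)\ge c$ for all $s$.

*Step 1. There is $c_1>0$ such that $a_s\le2a_{2s/3}$ implies*

$$P\{\mathrm{Cr}(4s/3,s)\}\ge c_1. \tag{10}$$

Suppose first that $a_s=s/4$. Take four copies of $X_s$, translated vertically by $0$, $s/2$, $s$ and $3s/2$. Consecutive black sets have interlaced contact points on the right side, so they meet. Their union crosses an $s\times2s$ rectangle the long way, and (2) gives (10).

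Suppose next that $a_s<s/4$, and put $t=2s/3$. By (9), $P\{H_s([0,2a_t])\}\ge1/8$. Place a copy of $X_t$ in $[-t/2,t/2]^2$. Place a copy of $H_s([0,2a_t])$ in the square

$$[t/2-s,\,t/2]\times[-a_t-s/2,\,-a_t+s/2],$$

which contains the first one. Its path starts outside the small square and ends on $\{t/2\}\times[-a_t,a_t]$. It must therefore meet the black set of $X_t$. Adding the mirror image of this event in the vertical axis, we get a crossing of a $4s/3\times s$ rectangle. Again (2) gives (10).

Decrease $c_1$ so that (10) also holds for $s=1$. Call $s\ge1$ *good* if (10) holds. Horizontal crossings can be glued by vertical crossings of squares. So (2) shows that, for good $s$ and every $k$,

$$P\{\mathrm{Cr}(ks,s)\}\ge c(k),\qquad P\{O(s)\}\ge c. \tag{11}$$

*Step 2. There is $c_2>0$ such that, if $s$ is good, $t\ge4s$ and $a_t<s$, then $P\{O(t)\}\ge c_2$.*

The event $H_t([0,a_t])$, its mirror image in the vertical axis and $O(s)$ together give a horizontal crossing of $[-t,t]\times[-t/2,t/2]$. Apply (9), (11) and (2), and then glue such crossings into a circuit.

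*Step 3. There is $M$ such that, if $s$ is good, then $a_t\ge s$ for some $t\in[4s,Ms]$.*

Take $\kappa$ and $t_0$ from (8), with $a=c_2$ and $\delta=1/100$. Choose $k$ with $(1-\kappa)^{k/2}\le1/100$, and put $M=8^{k+1}\max(4,t_0)$.

Suppose that $a_t<s$ for all $t\in[4s,Ms]$. By Step 2, (8) applies at the scales $t_j=8^j\max(4,t_0)s$, $1\le j\le k$. With probability at least $1-2\delta$, at least half of these scales satisfy $P^\phi(\widehat O(t_j))\ge\kappa$. By conditional independence, some $O(t_j)$ occurs with probability at least $0.97$.

Put $T=Ms$. A circuit as above contains an arc in $Q_T$ that separates $\{0\}\times[-s,s]$ from the left side of $Q_T$. One end of this arc lies on $\{0\}\times(s,T/2]$. So, in the presence of the circuit, $H_T([0,a_T])$ implies $H_T((a_T,T/2])$. This contradicts (9).

*Step 4. Conclusion.* Let $s$ be good, and take $t$ from Step 3. Put $s_i=(3/2)^it$. If $a_{s_{i+1}}>2a_{s_i}$ for all $i<m$, then

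$$2^ms\le a_{s_m}\le(3/2)^mMs/4,$$

which bounds $m$ in terms of $M$. By Step 1, there is thus a good scale in $[4s,M's]$, with $M'$ independent of $s$.

Since $1$ is good, every interval $[L/M',L]$ with $L\ge1$ contains a good scale. The lower bound of Theorem 2 follows from (11). The middle inequality is monotonicity, and the upper bound follows by duality. □

**6. The phase transition, proof of Theorems 1 and 3.** In this section $L$ is large and $\ell=L^{1/4}$.

PROPOSITION 7. *There is $c>0$ such that the following holds with probability at least $1-L^{-3}$. For every $w\in B(2L^2)$,*

$$P^\phi\{\text{a black path joins }\overline{B(w,2\ell)}\text{ to }\partial B(w,L^{1/2})\}\le L^{-c}. \tag{12}$$

PROOF. By Theorem 2 and (2), $\inf_{t\ge1}P\{O(t)\}>0$. Fix $z\in\mathbb Z^2$, and consider the scales $t_j=8^j\ell$, $1\le j\le k$, where $k=\lceil(\log L)/10\rceil$. For large $L$ we have $4t_k\le L^{1/2}$.

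Take $\kappa$ from (8), for a $\delta$ to be chosen. Call $j$ *bad* if the white version of $\widehat O(t_j)$, centered at $z$, has quenched probability less than $\kappa$. Each $j$ is bad with probability at most $\delta$. These events depend on $\phi$ in annuli at mutual distances at least $\ell$. By Lemma 1, at least half of the indices are bad with probability at most

$$2^k\big(\delta^{k/2}+CkLe^{-\ell^2}\big).$$

For a small fixed $\delta$ this is at most $L^{-8}$. We may therefore take a union bound over $z\in\mathbb Z^2\cap B(3L^2)$.

If fewer than half of the indices are bad, the quenched probability of having no white circuit is at most $(1-\kappa)^{k/2}\le L^{-c}$. Any such circuit blocks the path in (12) for all $w\in B(z,1)$. □

Theorem 1(b) follows by taking $w=0$ and $L=r^2$.

We now use exploration algorithms, as in [1, 9]. Let $D\subset B(L^2)$ be a closed rectangle or disc. Let $D_1,D_2\subset D$ be closed sets at distance at least $L$. Let $f$ be the indicator that $\mathfrak B_\ell\cap D$ connects $D_1$ to $D_2$. Given $\phi$, it is an increasing function of finitely many marks. Put $F_p=E_p^\phi f$. Let $I_x(p)$ be the increase of $F_p$ when $\sigma_x$ is set to $1$ rather than $-1$.

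LEMMA 8. *If $\phi$ satisfies (12), put $\delta_L=L^{-c}+2L^{-1/2}$, and otherwise put $\delta_L=1$. Then*

$$\sum_xI_x(1/2)^2\le\frac{4\delta_L}\alpha,\qquad\frac{dF_p}{dp}\ge\frac{\alpha}{\delta_L}F_p(1-F_p)\quad\text{for }0<p\le1/2.$$

PROOF. Choose $s$ uniformly in $[0,L]$, and let $\Sigma=\{z\in D;\operatorname{dist}(z,D_1)=s\}$. Every path from $D_1$ to $D_2$ in $D$ meets $\Sigma$.

Cover $D$ by closed grid squares of diameter $\ell$. To examine a square means to query all the marks within distance $\ell$ of it. Examine the squares meeting $\Sigma$. Then keep examining every square that contains a point already known to be joined to $\Sigma$ in $\mathfrak B_\ell\cap D$. This determines $f$.

A point $x$ is queried only if $\overline{B(x,2\ell)}$ meets $\Sigma$ or is joined to it by a black path. We have $\operatorname{dist}(x,\Sigma)\ge L^{1/2}$ except with probability $2L^{-1/2}$. By (12) and monotonicity in $p$, each point is queried with probability at most $\delta_L$ when $p\le1/2$.

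The OSSS inequality [20] applies to any function with values in $\{0,1\}$ of independent variables. It bounds the variance by the sum, over $x$, of the probability that $x$ is queried times the probability that resampling $\sigma_x$ changes the function. The latter probability is at most $I_x(p)$. Since $dF_p/dp=\alpha\sum_xI_x(p)$, the second assertion follows.

The first assertion is the level-one case of an argument of Schramm and Steif [23]. Let $p=1/2$, write $I_x=I_x(1/2)$, and let $q_x$ be the indicator that $x$ is queried. The marks are centered, so

$$\alpha I_x/2=E^\phi[f\sigma_x]=E^\phi[f\sigma_xq_x].$$

The variables $\sigma_xq_x$ are orthogonal, with second moments at most $\alpha\delta_L$. Hence

$$\frac\alpha2\sum_xI_x^2=E^\phi\Big[f\sum_xI_x\sigma_xq_x\Big]\le\Big(\alpha\delta_L\sum_xI_x^2\Big)^{1/2}.\qquad\square$$

PROOF OF THEOREM 3. Let $D$ be the rectangle, and $D_1,D_2$ its vertical sides. As in (44a), deleting $x$ changes $F_{1/2}$ by at most $I_x(1/2)$. Proposition 2, Lemma 8 and Proposition 7 give

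$$\operatorname{Var}F_{1/2}\le(4/\alpha)E\delta_L\le CL^{-c}.$$

By (3), replacing $\mathfrak B_\ell$ by $\mathfrak B$ changes the variance by at most $e^{-cL^{1/2}}$. This proves the first assertion.

By Theorem 2, Chebyshev's inequality and the Borel–Cantelli lemma, almost surely $P^\phi\{\mathrm{Cr}(2^{k+1}\rho,2^k)\}\ge c(2\rho)/2$ for all large $k$. This event implies $\mathrm{Cr}(\rho L,L)$ for $2^k\le L\le2^{k+1}$. □

PROOF OF THEOREM 1(a) AND (c). Fix $p<1/2$. Take $D=\overline{B(L+1)}$, $D_1=\overline{B(1)}$ and $D_2=\partial D$. If $\phi$ satisfies (12), then $F_{1/2}\le1/2$, and Lemma 8 gives

$$F_p\le\exp\big(-\alpha(1/2-p)/(2\delta_L)\big).$$

With Proposition 7 and (3), this shows that $u_p(r)=O(r^{-3})$.

Put $s=r^{3/4}$ and $r'=2r+s$. Cover $\partial B(r')$ by at most $Cr$ unit discs with centers $w$ on that circle. A black path from $\overline{B(1)}$ to $\partial B(r')$ contains a path from $\overline{B(1)}$ to $\partial B(r)$. For one of these centers, it also contains a path from $\overline{B(w,1)}$ to $\partial B(w,r)$.

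The discs $B(r)$ and $B(w,r)$ are at distance $s$. Apply (3) with truncation $s/4$, and then Lemma 1. For large $r$ we get

$$u_p(r')\le C_1r\,u_p(r)^2+e^{-r^{5/4}}.$$

Put $v(r)=\max(6C_1r\,u_p(r),\,e^{-r^{9/8}})$. Since $2r\le r'\le3r$, the last inequality gives $v(r')\le v(r)^2$ for large $r$.

Choose a large $r_0$ with $v(r_0)\le1/e$, and put $r_{k+1}=r_k'$. Then $v(r_k)\le e^{-2^k}$. Also $r_k\le C2^k$, because $\sum_kr_k^{-1/4}<\infty$. As $u_p$ is decreasing, (a) follows.

If $p>1/2$, then (a) applies to the white set. So a $2^{k+2}\times2^k$ rectangle fails to have a long black crossing with a probability that is summable in $k$. Almost surely, for all large $k$, the rectangles $[0,2^{k+2}]\times[0,2^k]$ and $[0,2^k]\times[0,2^{k+2}]$ are crossed the long way, and $O(2^k)$ occurs. The crossings form an unbounded black set, and the circuits show that the unbounded component is unique. □

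**7. The typical cell, proof of Theorem 5.** The typical cell $\mathcal C$ is the cell of the origin in $\phi_0\cup\{0\}$. Here $\phi_0$ is the reduced Palm process, which is isotropic and determinantal with Hermitian kernel [14].

Let $Y(\theta)$ be the squared distance from $0$ to $\partial\mathcal C$ in the direction $\theta$. In polar coordinates,

$$V=\frac12\int_0^{2\pi}Y(\theta)\,d\theta,\qquad\int_{\mathcal C}|z|^2dz=\frac14\int_0^{2\pi}Y(\theta)^2d\theta.$$

Campbell's formula gives $EV=\pi$ and $E\int_{\mathcal C}|z|^2dz=\pi E\operatorname{dist}(0,\phi)^2$. Hence $EY(\theta)=1$ and $EY(\theta)^2=2E\operatorname{dist}(0,\phi)^2$.

By Kostlan's theorem (see [14]), the squared moduli of the points of $\phi$ are distributed as independent Gamma variables with parameters $1,2,3,\dots$. Keeping only the first three,

$$E\operatorname{dist}(0,\phi)^2\le\int_0^\infty(1+t)(1+t+t^2/2)e^{-3t}\,dt=\frac{19}{27}.$$

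The variables $Y(\theta)$ and $Y(\theta+\pi)$ are decreasing functions of the restrictions of $\phi_0$ to two opposite open half-planes. By (F3), $EY(\theta)Y(\theta+\pi)\le1$.

Finally, $V/\pi$ is the average over $\theta$ of $(Y(\theta)+Y(\theta+\pi))/2$. Jensen's inequality gives

$$\frac{EV^2}{\pi^2}\le\frac{EY(0)^2+EY(0)Y(\pi)}2\le\frac{19}{27}+\frac12=\frac{65}{54}.\qquad\square$$

PROBLEM 1. We have not proved that the crossing probabilities converge as $L\to\infty$. Do they converge to Cardy's formula?

PROBLEM 2. The proof of Proposition 3 uses the holomorphic form of the Ginibre kernel. Do Theorems 1–3 hold for every stationary isotropic determinantal process in the plane?

## REFERENCES

[1] Ahlberg, D., Griffiths, S., Morris, R. and Tassion, V. (2016). Quenched Voronoi percolation. *Adv. Math.* **286**.

[2] Ameur, Y., Kang, N.-G. and Makarov, N. (2019). Rescaling Ward identities in the random normal matrix model. *Constr. Approx.* **50**.

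[3] Anari, N., Oveis Gharan, S. and Rezaei, A. (2016). Monte Carlo Markov chain algorithms for sampling strongly Rayleigh distributions and determinantal point processes. *Proc. COLT*.

[4] Bauerschmidt, R., Bourgade, P., Nikula, M. and Yau, H.-T. (2017). Local density for two-dimensional Coulomb gas. *Comm. Math. Phys.* **356**.

[5] Beffara, V. and Gayet, D. (2017). Percolation without FKG. Preprint.

[6] Bollobás, B. and Riordan, O. (2006). The critical probability for random Voronoi percolation in the plane is 1/2. *Probab. Theory Related Fields* **136**.

[7] Bufetov, A. I. and Qiu, Y. (2017). Conditional measures of generalized Ginibre point processes. *J. Funct. Anal.* **272**.

[8] Bufetov, A. I., Qiu, Y. and Shamov, A. (2021). Kernels of conditional determinantal measures and the Lyons–Peres completeness conjecture. *J. Eur. Math. Soc.* **23**.

[9] Duminil-Copin, H., Raoufi, A. and Tassion, V. (2019). Exponential decay of connection probabilities for subcritical Voronoi percolation in $\mathbb R^d$. *Probab. Theory Related Fields* **173**.

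[10] Gilbert, E. N. (1962). Random subdivisions of space into crystals. *Ann. Math. Statist.* **33**.

[11] Ghosh, S., Krishnapur, M. and Peres, Y. (2016). Continuum percolation for Gaussian zeroes and Ginibre eigenvalues. *Ann. Probab.* **44**.

[12] Ghosh, S. and Peres, Y. (2017). Rigidity and tolerance in point processes: Gaussian zeros and Ginibre eigenvalues. *Duke Math. J.* **166**.

[13] Glazman, A., Harel, M. and Zelesko, N. (2025). Planar percolation and the loop $O(n)$ model. Preprint.

[14] Goldman, A. (2010). The Palm measure and the Voronoi tessellation for the Ginibre process. *Ann. Appl. Probab.* **20**. arXiv:math/0610243.

[15] Hayen, A. and Quine, M. P. (2002). Areas of components of a Voronoi polygon in a homogeneous Poisson process in the plane. *Adv. in Appl. Probab.* **34**.

[16] Hough, J. B., Krishnapur, M., Peres, Y. and Virág, B. (2006). Determinantal processes and independence. *Probab. Surv.* **3**.

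[17] Köhler-Schindler, L. and Tassion, V. (2023). Crossing probabilities for planar percolation. *Duke Math. J.* **172**.

[18] Lyons, R. (2014). Determinantal probability: Basic properties and conjectures. *Proc. ICM* **IV**. arXiv:1406.2707.

[19] Muirhead, S., Rivera, A. and Vanneuville, H. (2023). The phase transition for planar Gaussian percolation models without FKG. *Ann. Probab.* **51**.

[20] O'Donnell, R., Saks, M., Schramm, O. and Servedio, R. A. (2005). Every decision tree has an influential variable. *Proc. FOCS*.

[21] OpenAI (2026). Cardy's formula for critical Poisson–Voronoi percolation. Preprint, github.com/openai/math.

[22] Poinas, A., Delyon, B. and Lavancier, F. (2019). Mixing properties and central limit theorem for associated point processes. *Bernoulli* **25**.

[23] Schramm, O. and Steif, J. E. (2010). Quantitative noise sensitivity and exceptional times for percolation. *Ann. of Math.* **171**.

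[24] Tassion, V. (2016). Crossing probabilities for Voronoi percolation. *Ann. Probab.* **44**.
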